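\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[UKenglish]{babel}
\usepackage{a4wide}
\usepackage{hyperref}

\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\im}{im}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\begin{document}

\title{Short primitive positive definitions\\ for all constraint languages with few subpowers}
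\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A finite constraint language has \emph{few subpowers} if only $2^{\mathrm{poly}(n)}$ relations of arity $n$ can be defined from it by primitive positive formulas. Bul\'in and Kompatscher conjectured that each of these relations then has a definition of polynomial length. They proved this when the polymorphisms generate a residually finite variety.

First, we prove the conjecture for every finite constraint language. Second, we show that the definition can be written down in polynomial time from generators of the relation, and that this remains true for promise templates $(\A,\B)$ in which only $\B$ has few subpowers. Both results follow from a local-to-global theorem for minions that are closed under an edge operation.
\end{abstract}

\section{Introduction}

A \emph{primitive positive} (pp) formula is built from atomic formulas using conjunction and existential quantification. Such formulas are the gadgets of constraint satisfaction: a relation is pp-definable in a structure $\A$ exactly when it is a projection of the solution set of an instance of the constraint satisfaction problem (CSP) over $\A$. This paper is about how large the gadgets have to be.

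A basic example is the relation $x_1+\cdots+x_n=0$ over $\mathbb{Z}_2$. It has $2^{n-1}$ tuples, but it is defined by a linear number of ternary equations, using one quantified variable for each partial sum. Another example is 2-SAT. Every relation that it defines is the conjunction of its binary projections, so quadratic length is enough. By contrast, 3-SAT defines all $2^{2^n}$ Boolean relations of arity $n$, and most of them need formulas of exponential length.

In general, a finite structure $\A$ with finitely many relations has \emph{short definitions} if every $n$-ary relation that is pp-definable in $\A$ has a pp-definition of length polynomial in $n$. It has \emph{few subpowers} if the number of these relations is $2^{\mathrm{poly}(n)}$. Structures with few subpowers were characterised by Berman et al.~\cite{BIMMVW} as those with an \emph{edge} polymorphism. They include all structures with a Mal'tsev or a near-unanimity polymorphism, and their CSPs are solvable in polynomial time~\cite{IMMVW}. Counting formulas shows that short definitions imply few subpowers. The converse is the following conjecture.

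\begin{conjecture}[Bul\'in and Kompatscher~\cite{BK}]\label{conj}
Every finite structure with finitely many relations and few subpowers has short definitions.
\end{conjecture}

The study of definitions with polynomially many variables, and the two-element case, go back to Lagerkvist and Wahlstr\"om~\cite{LW}. Bul\'in and Kompatscher~\cite{BK} obtained definitions of length $O(n^k)$ for structures with a $k$-edge polymorphism whose polymorphism algebra generates a residually finite variety. This covers all three-element domains, and it is the strongest earlier result that we know of. Their auxiliary variables range over subdirectly irreducible algebras, whose size is bounded by residual finiteness. That assumption already fails for subgroups of powers of the dihedral group of order eight.

Without the assumption, Aichinger, Mayr, and McKenzie~\cite{AMM} showed that all subpowers of a finite algebra with an edge term are pp-definable from a single relation. Aichinger and Mayr~\cite{AM} proved a related finiteness theorem for functions between two different sets. These results do not give a polynomial bound on the length of the definitions.

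\paragraph{Contributions.}
Our main result confirms Conjecture~\ref{conj}.

\begin{theorem}\label{thm:main}
A finite structure with finitely many relations has short definitions if and only if it has few subpowers.
\end{theorem}

We derive it from a statement about promise templates, in which the formula is explicit and nothing is assumed about the first structure.

\begin{theorem}\label{thm:promise}
Let $\A\to\B$ be finite structures with finitely many relations, and suppose that $\B$ has an edge polymorphism. There is a polynomial-time algorithm that, given tuples $g_1,\dots,g_m\in A^n$, outputs a pp-formula that holds in $\A$ at each $g_j$ and that defines in $\B$ the relation
\[
\{f(g_1,\dots,g_m)\mid f\text{ is an $m$-ary polymorphism of }(\A,\B)\}.
\]
\end{theorem}

The same proof gives a quantitative form of the theorem of~\cite{AMM}. It applies, for instance, to every finite group, ring, or quasigroup.

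\begin{corollary}\label{cor:algebra}
Every finite algebra with an edge term has one subpower $R_0$ from which each nonempty $n$-ary subpower has a pp-definition of length polynomial in $n$.
\end{corollary}

The choice of formula is related to the notion of \emph{additivity}, which Nakajima and \v{Z}ivn\'y~\cite{NZ} introduced to classify symmetric versus functional promise CSPs. For an additive template, the behaviour of a polymorphism on a disjoint union of two sets of coordinates is determined by its behaviour on the two sets, and one can therefore follow it along a chain of growing unions. For our purposes this means that the value on a set $S$ can be certified by bounded-size constraints among the sets $S\cap\{1,\dots,j\}$ and $\{j\}$.

Our formula consists of such chains and nothing else. Its variables are the values of an unknown polymorphism on inputs described by a bounded number of given sets and initial segments. Polymorphisms of structures with few subpowers need not be additive: they may be polynomials of higher degree in some directions and unconstrained in others. The work lies in showing that the same variables still suffice.

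We prove this first for functions with values in an Abelian group (Section~\ref{sec:linear}). The tools are the noetherianity theorems of Sam and Snowden~\cite{SS}, the classical Artin--Rees argument, and repeated differencing in the style of Fr\'echet and van der Corput. We then pass through the congruences of the target one at a time (Section~\ref{sec:short}). The Abelian steps use a version of the difference clonoid that appears in Kompatscher's work~\cite{Kom}. The non-Abelian steps use a variant of the parallelogram theorem of Kearnes and Szendrei~\cite{KS}.

\section{Preliminaries}

We write $[m]=\{1,\dots,m\}$. A function $y\in A^I$ is called a \emph{point} or a \emph{word}, the elements of $I$ are its \emph{positions}, and $\im y$ is its image. Equality is allowed in pp-formulas.

\paragraph{Minions}
Let $A$ and $B$ be nonempty finite sets. For $f\colon A^I\to B$ and $\alpha\colon I\to J$, the \emph{minor} $f^\alpha\colon A^J\to B$ is given by $f^\alpha(y)=f(y\circ\alpha)$. A \emph{minion} $\M$ from $A$ to $B$ consists of nonempty sets $\M(I)$ of functions $A^I\to B$, one for each nonempty finite set $I$, that are closed under minors. We write $\M(m)$ for $\M([m])$. The minion is \emph{closed under} an operation on $B$ if each $\M(I)$ is closed under applying that operation pointwise.

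For structures $\A\to\B$, the homomorphisms $\A^I\to\B$ are the \emph{polymorphisms} of $(\A,\B)$. They form a minion $\Pol(\A,\B)$, which is closed under every polymorphism of $\B$. The term operations of a finite algebra also form a minion. A \emph{subpower} of an algebra is a subuniverse of one of its finite powers.

\paragraph{Edge operations}
For $k\ge2$, an operation $e$ of arity $k+1$ is a \emph{$k$-edge operation} if
\[
e(y,y,x,x,\dots,x)=e(y,x,y,x,\dots,x)=x,
\]
and $e(x,x,x,\dots,x,y,x,\dots,x)=x$ whenever the single $y$ is in one of the last $k-2$ positions.

\begin{theorem}[\cite{BIMMVW}]\label{thm:edge}
A finite structure has few subpowers if and only if it has a $k$-edge polymorphism for some $k$. A finite algebra with an edge term has $2^{\mathrm{poly}(n)}$ subpowers of arity $n$, and it generates a congruence modular variety.
\end{theorem}

\paragraph{Commutators}
A congruence $\mu$ is \emph{Abelian} if $[\mu,\mu]=0$. We need the following standard facts.

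\begin{theorem}[{\cite[Chapters 4 and 5]{FM}}]\label{thm:comm}
The following hold in a congruence modular variety.
\begin{enumerate}
\item The commutator distributes over joins in each argument, and $[\alpha,\beta]\le\alpha\wedge\beta$. For $\eta\le\eta^+$, the congruence $\eta^+/\eta$ is Abelian if and only if $[\eta^+,\eta^+]\le\eta$.
\item There is a term $p$ satisfying $p(x,y,y)=x$ such that, for each Abelian congruence $\mu$, every $\mu$-class is an Abelian group, with any chosen element as zero, in which $p(x,y,z)=x-y+z$. Moreover,
$f(p(\mathbf x,\mathbf y,\mathbf z))=p(f(\mathbf x),f(\mathbf y),f(\mathbf z))$
for every term operation $f$ and all tuples $\mathbf x,\mathbf y,\mathbf z$ that are coordinatewise $\mu$-related.
\end{enumerate}
\end{theorem}

\paragraph{Modules}
Fix $\Lambda=\mathbb{Z}/q\mathbb{Z}$. In this paper a \emph{module} is a contravariant functor $N$ from finite sets to $\Lambda$-modules. Thus each map $\alpha\colon I\to J$ induces $\alpha^*\colon N(J)\to N(I)$. Maps of modules are natural transformations.

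For a finite alphabet $\Sigma$, let $W_\Sigma(I)$ be the free $\Lambda$-module with basis $\{[w]\mid w\in\Sigma^I\}$, and put $\alpha^*[w]=[w\circ\alpha]$. Maps $W_\Sigma\to N$ correspond to elements $\gamma\in N(\Sigma)$, through
\[
\varphi_\gamma([w])=w^*\gamma .
\]
In particular, $W_\Sigma$ is projective. A finite direct sum of modules $W_\Sigma$ is called \emph{free}, and its quotients are called \emph{finitely generated}.

We identify $W_\Sigma(I)$ with $V^{\otimes I}$, where $V$ has a basis $(v_a)_{a\in\Sigma}$. An \emph{ideal} is a family of $\Lambda$-submodules $\fb(I)\subseteq V^{\otimes I}$ that is closed under renaming the positions and under tensoring with a vector placed at a new position. We write $(u_1\cdots u_s)$ for the ideal generated by $u_1\otimes\cdots\otimes u_s$, which is everything if $s=0$. We write $(u^n)$ when all $n$ factors equal $u$, and $u\fb$ for the ideal generated by the tensors $u\otimes b$ with $b$ in $\fb$.

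\begin{theorem}[{\cite[Sections 7.1 and 8.1]{SS}}]\label{thm:noeth}
Every submodule of a finitely generated module is finitely generated. Every ideal is finitely generated.
\end{theorem}

In the language of~\cite{SS}, the first statement follows from the noetherianity of $\mathrm{FS}^{\mathrm{op}}$-modules, because $W_\Sigma$ is already finitely generated under surjections. The second is a case of the noetherianity of $\mathrm{FI}_{|\Sigma|}$-modules. It follows that finitely generated modules form an Abelian category in which every object has a free resolution. From now on, all modules are finitely generated.

\section{Frames and gluing}\label{sec:linear}

We begin with the local-to-global property on which the paper rests.

\begin{definition}
A \emph{frame} is a pair $(m,\mathcal B)$, where $m\ge1$ and $\mathcal B$ is a family of subsets of $[m]$ that contains the initial segments $[1],\dots,[m]$. A \emph{$c$-partition} is the partition of $[m]$ into the atoms of the Boolean algebra generated by at most $c$ members of $\mathcal B$.

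For a partition $P$, the \emph{cell} $A[P]$ is the set of points of $A^m$ that are constant on the blocks of $P$. We let $A[c]$ be the union of the cells of all $c$-partitions.
\end{definition}

\begin{definition}
Let $\M$ be a minion from $A$ to $B$. A \emph{local solution of level $c$} is a map $\tau\colon A[c]\to B$ that agrees, on the cell of each $c$-partition, with some member of $\M(m)$.

We say that $\M$ \emph{glues} if for every $c$ there is $c'\ge c$ such that, in every frame, every local solution of level $c'$ agrees on all of $A[c]$ with a single member of $\M(m)$.
\end{definition}

A local solution restricts to a local solution of any smaller level. It is essential that $c'$ does not depend on the frame. The aim of this section is the following theorem.

\begin{theorem}\label{thm:linear}
Let $M$ be a finite Abelian group, and let $\K$ be a minion from a finite set $S$ to $M$ that is closed under addition. Then $\K$ glues.
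\end{theorem}

\subsection{Levels}

We work on the dual side, with the linear equations that the members of $\K$ satisfy. For a partition $P$ of $[m]$, let $\pi_P\colon[m]\to P$ be the quotient map. Given a frame and a module $N$, define
\[
N^{(c)}=\sum_{P\text{ a $c$-partition}}\pi_P^*N(P)\ \subseteq\ N(m),
\]
and say that its elements have \emph{level $c$}. These subgroups increase with $c$. A map $N\to N'$ sends $N^{(c)}$ into $N'^{(c)}$, and onto it if the map is surjective. The group $W_\Sigma^{(c)}$ is spanned by the words in $\Sigma[c]$. Since a singleton is a difference of two initial segments, changing a word in one position raises its level by at most two.

For a submodule $Y\subseteq X$, an element of $Y(m)$ could have a small level in $X$ but only a large level in $Y$. We have to rule this out. Fix an arbitrary sequence of frames $(m_t,\mathcal B_t)_{t\ge1}$ until the proof of Theorem~\ref{thm:linear}.

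\begin{definition}
A sequence $(z_t)\in\prod_tN(m_t)$ is \emph{short in $N$} if there is one $c$ such that every $z_t$ has level $c$ in its frame. We let $LN$ be the quotient of $\prod_tN(m_t)$ by the short sequences.
\end{definition}

The functor $L$ is additive. It is right exact because short sequences lift along surjections. Let $L_i$ be its left derived functors, and call $N$ \emph{acyclic} if $L_iN=0$ for all $i\ge1$. For $Y\subseteq X$, the map $LY\to LX$ is injective exactly when every sequence in $Y$ that is short in $X$ is also short in $Y$. By the long exact sequence, this holds whenever $L_1(X/Y)=0$.

In a free resolution $\cdots\to F_1\to F_0\to N$, by a \emph{cycle} of degree $0$ we mean an element that maps to zero in $N$.

\begin{lemma}\label{lem:criterion}
Suppose that $N$ has a free resolution in which, for each $i$ and $c$, there is $c'$ such that in every frame each cycle in $F_i^{(c)}$ is the boundary of an element of $F_{i+1}^{(c')}$. Then $N$ is acyclic.
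\end{lemma}
\begin{proof}
Let $i\ge1$, and let $z$ be a sequence in $F_i$ whose boundary is short. By assumption $\partial z=\partial x$ for a short $x$. Then $z-x$ is a sequence of cycles, and hence of boundaries. So the class of $z$ in $LF_i$ is a boundary.
\end{proof}

\subsection{Thickened modules}

Let $E$ be an equivalence relation on $\Sigma$; we do not distinguish it from the corresponding partition. An \emph{$E$-difference} is a vector $v_a-v_b$ with $a\mathrel Eb$. Let $\fd_E^{\,j}$ be the ideal generated by the tensor products of $j$ many $E$-differences.

This ideal is a submodule of $W_\Sigma$. Indeed, every $\alpha^*$ is a composition of renamings, deletions and duplications of positions. Deleting a position that carries $v_a-v_b$ gives zero. Duplicating it gives
\[
v_a\otimes v_a-v_b\otimes v_b=(v_a-v_b)\otimes v_a+v_b\otimes(v_a-v_b).
\]

\begin{definition}
For $d\ge0$, the module $T(\Sigma,E,d)=W_\Sigma/\fd_E^{\,d+1}$ is called \emph{thickened}. A module has \emph{rank at most $\rho$} if it is a subquotient of a finite direct sum of thickened modules in each of which $E$ has at most $\rho$ classes. Only the zero module has rank at most $-1$.
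\end{definition}

Modules of rank at most $\rho$ are closed under subquotients and finite direct sums. Taking $E$ to be equality shows that $W_\Sigma$ is thickened.

The next proof is where the initial segments are used. It extends summation along a chain from additive functions to polynomials of degree $d$.

\begin{lemma}\label{lem:thick}
Every thickened module is acyclic.
\end{lemma}
\begin{proof}
First let $N=T(\Sigma,\Sigma^2,d)$, so that all letters are equivalent. Take any free resolution $F_\bullet$ of $N$. We verify the condition of Lemma~\ref{lem:criterion} with $c'=c+2d+3$.

For $2\le j\le m$, let $\sigma_j$ be the operator induced by the map $[m]\to[m]$ that sends $j$ to $1$ and fixes all other positions. Put $\delta_j=1-\sigma_j$. These operators commute with each other and with all maps of modules. Write $\sigma_J$ and $\delta_J$ for their products over $J\subseteq[2,m]$. Expand $\prod_j(\sigma_j+\delta_j)$ from left to right, stopping as soon as $d+1$ factors $\delta_j$ have been chosen. This gives
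\begin{equation}\label{eq:tel}
1=\sum_{|J|\le d}\sigma_{[2,m]\setminus J}\,\delta_J\ +\sum_{|J|=d+1}\delta_J\,\sigma_{[2,\max J]\setminus J}.
\end{equation}
Let $z\in F_i^{(c)}$ be a cycle. We fill each term of~\eqref{eq:tel}, applied to $z$, separately.

Suppose that $|J|\le d$. Let $\beta\colon[m]\to J\cup\{1\}$ fix $J$ and send everything else to $1$, and let $\iota$ be the inclusion of $J\cup\{1\}$ in $[m]$. The term is $\beta^*(\iota^*\delta_Jz)$. The element in parentheses is a cycle, so it equals $\partial x$ for some $x\in F_{i+1}(J\cup\{1\})$. Thus the term is the boundary of $\beta^*x$, which has level $2d$.

Suppose that $|J|=d+1$. The cycle $z'=\sigma_{[2,\max J]\setminus J}\,z$ has level $c+2d+2$: add the initial segments that isolate the elements of $J$. Put $H=J\cup\{1\}$. For any module $N'$, consider its shift $Q\mapsto N'(H\sqcup Q)$. Shifting is exact, and it takes $W_\Sigma$ to a direct sum of $|\Sigma|^{|H|}$ copies of $W_\Sigma$. So the shift of $F_\bullet$ is a free resolution of the shift of $N$.

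The operator $\delta_J$ involves only positions in $H$, so it is a chain endomorphism of the shifted resolution. It is zero on the shift of $N$, because $\delta_J[w]$ has the $d+1$ factors $v_{w(j)}-v_{w(1)}$. Hence it is null-homotopic, say through module maps $h$. Evaluating at $Q=[m]\setminus H$ gives $\delta_Jz'=\partial hz'$.

A map of free modules sends a word $w$ to a linear combination of words $g\circ w$, where $g$ is a map of alphabets. Therefore $h$ sends a word $w$ to a combination of words whose restriction to $Q$ has the form $g\circ w|_Q$. After also adding the initial segment $[1]$, we see that $hz'$ has level $c+2d+3$. This settles the first case.

Next let $C$ be a finite set, and tensor the resolution with $W_C$, separately at each finite set. Since $W_{\Sigma'}\otimes W_C=W_{\Sigma'\times C}$, we obtain a free resolution of $N\otimes W_C$. A cycle of level $c$ in it has the form $\sum_{w\in C[c]}z_w\otimes[w]$, where each $z_w$ is a cycle of level $c$. Filling each $z_w$ gives a filling of level $2c+2d+3$. So $N\otimes W_C$ is acyclic.

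Finally, let $E$ be arbitrary and put $C=\Sigma/E$. We have $N\otimes W_C=T(\Sigma\times C,E',d)$, where $E'$ relates pairs with the same second coordinate. Consider the map of alphabets $a\mapsto(a,a/E)$. It has a left inverse, which sends $(a,U)$ to $a$ if $a\in U$ and to a fixed element of $U$ otherwise. Both maps preserve the equivalence relations. Hence $T(\Sigma,E,d)$ is a direct summand of $N\otimes W_C$, and so it is acyclic.
\end{proof}

\subsection{Reducing the rank}

We now show that killing a product of differences between inequivalent letters lowers the rank. We start with a form of the Artin--Rees lemma.

\begin{lemma}\label{lem:AR}
For every ideal $\fb$ and every $u\in V$ there is $n$ such that $\fb\cap(u^n)\subseteq u\fb$.
\end{lemma}
\begin{proof}
Add a letter $\ast$ to $\Sigma$, and grade words by the number of occurrences of $\ast$. Let $\psi$ be the linear map on tensors that replaces each $v_\ast$ by $u$. The homogeneous tensors $x$ with $\psi(x)$ in $\fb$ span an ideal $\fc$ over the larger alphabet. By Theorem~\ref{thm:noeth}, $\fc$ is generated by such tensors of degree less than some $n$.

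An element of $\fb\cap(u^n)$ equals $\psi(x)$ for some $x$ that is homogeneous of degree $n$, and this $x$ lies in $\fc$. So $x$ is a linear combination of generators tensored with words, and we may keep only the terms of degree $n$. Each of the remaining words contains $\ast$. Thus $\psi(x)$ lies in $u\fb$.
\end{proof}

\begin{lemma}\label{lem:drop}
Let $E$ have $\rho$ classes, and let $u_i=v_{a_i}-v_{b_i}$ for $i\in[s]$, where $a_i$ and $b_i$ are not $E$-equivalent. If a submodule $Z\subseteq W_\Sigma$ contains $\fd_E^{\,d+1}$ and $(u_1\cdots u_s)$, then $W_\Sigma/Z$ has rank at most $\rho-1$.
\end{lemma}
\begin{proof}
If $s=0$, the quotient is zero. Otherwise put $\fa=\fd_E^{\,d+1}$ and $\fb_i=(u_1\cdots u_i)+\fa$. Choose $n$ for which Lemma~\ref{lem:AR} holds for all the pairs $\fb_{i-1},u_i$. Since $\fa\subseteq\fb_{i-1}$,
\[
\fb_{i-1}\cap\big((u_i^n)+\fa\big)=\big(\fb_{i-1}\cap(u_i^n)\big)+\fa\subseteq\fb_i .
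\]
The ideal $\fb_0$ is everything, so by induction $\bigcap_i\big((u_i^n)+\fa\big)\subseteq\fb_s\subseteq Z$.

Let $E_i$ be obtained from $E$ by merging the classes of $a_i$ and $b_i$. Every $E_i$-difference is a linear combination of $u_i$ and $E$-differences. When a product of $n+d$ of them is expanded, each term has at least $n$ factors $u_i$ or at least $d+1$ factors that are $E$-differences. Hence $\fd_{E_i}^{\,n+d}\subseteq(u_i^n)+\fa$. It follows that $W_\Sigma/Z$ is a quotient of $W_\Sigma/\bigcap_i\fd_{E_i}^{\,n+d}$. This module embeds in $\bigoplus_iT(\Sigma,E_i,n+d-1)$, and each $E_i$ has $\rho-1$ classes.
\end{proof}

Thickened modules have a grading that we use next. The \emph{type} of a word $w\in\Sigma^I$ is the partition of $I$ in which $i$ and $j$ share a block exactly when $w(i)\mathrel Ew(j)$. The ideal $\fd_E^{\,d+1}$ is spanned by elements all of whose words have the same type. So if $X$ is a direct sum of thickened modules, then $X(I)=\bigoplus_PX(I)_P$, where $P$ ranges over the partitions of $I$. We call the summands of an element its \emph{components}.

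\begin{lemma}\label{lem:cover}
Let $X$ be a finite direct sum of thickened modules with at most $\rho$ classes each, and let $Y\subseteq X$ be a submodule. There are another such direct sum $\tilde X$ and a map $r\colon\tilde X\to X$ with the following properties.
\begin{enumerate}
\item The image of $r$ contains $Y$, and every sequence in $Y$ that is short in $X$ is the image of a sequence that is short in $\tilde X$.
\item The module $\tilde X/r^{-1}(Y)$ has rank at most $\rho-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d$ be the largest of the parameters $d$ in the summands of $X$. Suppose that $\gamma\in X(J)_P$. We first observe that
\begin{equation}\label{eq:hom}
\varphi_\gamma\colon W_J\to X\text{ kills }\fd_P^{\,d+1},\text{ and the induced map on }T(J,P,d)\text{ preserves types.}
\end{equation}
By linearity it is enough to check this when $\gamma$ is the class of a word $w\in\Sigma^J$ of type $P$. Then $\varphi_\gamma$ applies $w$ letter by letter, and two letters of $J$ are $P$-equivalent exactly when their images are $E$-equivalent. This proves~\eqref{eq:hom}.

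Let $Y^\sharp\supseteq Y$ be the submodule of $X$ generated by all components of all elements of $Y$. By Theorem~\ref{thm:noeth}, finitely many nonzero components $\gamma_j\in X(J_j)_{P_j}$ generate it. Each $P_j$ has at most $\rho$ blocks. Put $\tilde X=\bigoplus_jT(J_j,P_j,d)$, and let $r$ be induced by the maps $\varphi_{\gamma_j}$. Then $r$ preserves types and has image $Y^\sharp$.

For the first property, take a frame and $y\in Y(m)\cap X^{(c)}$. Each nonzero component of $y$ has a type $P$ that is the type of a word of level $c$. So $P$ is refined by a $c$-partition. The component lies in $Y^\sharp$, and therefore has a preimage in $\tilde X(m)_P$. It remains to see that $\tilde X(m)_P\subseteq\tilde X^{(c+2d)}$.

Let $w$ be a word of type $P$ in one of the summands of $\tilde X$. Replace each letter of $w$ by a fixed representative of its class, obtaining a word $w_0$ of level $c$. Expand
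\[
[w]=\bigotimes_{i\in[m]}\big(v_{w_0(i)}+(v_{w(i)}-v_{w_0(i)})\big).
\]
The terms with more than $d$ differences vanish in $\tilde X$. The others involve only words that differ from $w_0$ in at most $d$ positions, and these have level $c+2d$.

For the second property, fix $j$ and drop it from the notation. Let $Z=\varphi_\gamma^{-1}(Y)\subseteq W_J$. Since $\tilde X/r^{-1}(Y)$ is a quotient of the direct sum of the modules $W_J/Z$, it suffices to bound the rank of $W_J/Z$. By~\eqref{eq:hom}, $Z$ contains $\fd_P^{\,d+1}$. This is enough if $P$ has fewer than $\rho$ blocks, so suppose that it has exactly $\rho$.

Choose $y\in Y(J)$ of which $\gamma$ is the component of type $P$. Let $P'\ne P$ be the type of another nonzero component $\gamma'$ of $y$. As $P'$ has at most $\rho$ blocks, it does not refine $P$. So some $a,b\in J$ are $P'$-equivalent but not $P$-equivalent. List $d+1$ copies of $v_a-v_b$, do the same for every such $P'$, and call the resulting list $u_1,\dots,u_s$.

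By~\eqref{eq:hom}, each $\varphi_{\gamma'}$ kills $(u_1\cdots u_s)$. On this ideal $\varphi_\gamma$ therefore equals $\varphi_y$, which takes values in $Y$. Hence $Z$ contains $(u_1\cdots u_s)$, and Lemma~\ref{lem:drop} applies.
\end{proof}

\subsection{\texorpdfstring{Proof of Theorem~\ref{thm:linear}}{Proof of the linear case}}

\begin{proposition}\label{prop:exact}
If $X$ is a finite direct sum of thickened modules and $Y\subseteq X$ is a submodule, then $LY\to LX$ is injective.
\end{proposition}
\begin{proof}
Assume that all modules of rank at most $\rho-1$ are acyclic; for $\rho=0$ this is trivial. We prove the proposition for sums $X$ with at most $\rho$ classes in each summand, and then show that all modules of rank at most $\rho$ are acyclic. The result follows by induction.

Take $r\colon\tilde X\to X$ from Lemma~\ref{lem:cover}, and put $\tilde Y=r^{-1}(Y)$. By assumption, $\tilde X/\tilde Y$ is acyclic. A sequence in $Y$ that is short in $X$ has a preimage that is short in $\tilde X$. This preimage lies in $\tilde Y$, and it is short in $\tilde Y$ because $L_1(\tilde X/\tilde Y)=0$. Its image is therefore short in $Y$. So $LY\to LX$ is injective. This holds for all pairs $Y\subseteq X$ under consideration, and consequently
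\begin{equation}\label{eq:inj}
LZ\to LY\text{ is injective whenever }Z\subseteq Y\subseteq X.
\end{equation}

We next show, by induction on $i\ge1$ and for all such pairs at once, that $L_iY=0$. The module $\tilde X$ is acyclic by Lemma~\ref{lem:thick}, and so is $\tilde X/\tilde Y$. By the long exact sequence, $\tilde Y$ is acyclic. The sequence $0\to\ker r\to\tilde Y\to Y\to0$ then identifies $L_iY$ with the kernel of $L_{i-1}(\ker r)\to L_{i-1}\tilde Y$. For $i=1$ this kernel is zero by~\eqref{eq:inj}, applied in $\tilde X$. For $i>1$ it is zero by the inductive hypothesis, applied to $\ker r\subseteq\tilde X$.

Finally, a module of rank at most $\rho$ has the form $Y/Z$ with $Z\subseteq Y\subseteq X$. Both $Y$ and $Z$ are acyclic, so by~\eqref{eq:inj} and the long exact sequence $Y/Z$ is acyclic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Embed $M$ in $\Lambda^\ell$ for suitable $q$ and $\ell$, and put $X=W_S^\ell$. There is a perfect pairing between the functions $S^I\to\Lambda^\ell$ and $X(I)$, and it satisfies $\langle f,\alpha^*z\rangle=\langle f^\alpha,z\rangle$. For $I\neq\emptyset$, let $Y(I)$ be the annihilator of the subgroup $\K(I)$, and let $Y(\emptyset)=X(\emptyset)$. As $\K$ is closed under minors, $Y$ is a submodule of $X$.

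Fix $c$. There is $c'\ge c$ such that $Y(m)\cap X^{(c)}\subseteq Y^{(c')}$ in every frame. Otherwise, for each $t$ we could choose a frame and an element $z_t\in Y(m_t)\cap X^{(c)}$ outside $Y^{(t)}$. The sequence $(z_t)$ would be short in $X$ but not in $Y$, contradicting Proposition~\ref{prop:exact} for this sequence of frames.

Let $\tau$ be a local solution of level $c'$. Suppose that $z$ is supported on $S[c]$ and annihilates $\K(m)$. Then $z\in Y^{(c')}$, so $z$ is a sum of elements of $Y(m)$, each supported on the cell of one $c'$-partition. On each cell $\tau$ agrees with a member of $\K(m)$, and hence $\langle\tau,z\rangle=0$. Thus the restriction of $\tau$ to $S[c]$ lies in the double annihilator of the restriction of $\K(m)$ to $S[c]$. Over $\mathbb Z/q\mathbb Z$, a subgroup of a finite free module equals its double annihilator. The theorem follows.
\end{proof}

\section{Short definitions}\label{sec:short}

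In this section we extend Theorem~\ref{thm:linear} from Abelian groups to all edge operations.

\begin{theorem}\label{thm:glue}
Let $\M$ be a minion from $A$ to $B$ that is closed under an edge operation on $B$. Then $\M$ glues.
\end{theorem}

We first deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:promise}]
Apply Theorem~\ref{thm:glue} to $\Pol(\A,\B)$ with $c=|A|$, and let $c'$ be the resulting constant. For $i\in[n]$, let $y_i=(g_1(i),\dots,g_m(i))\in A^m$. Let $\mathcal B$ consist of the initial segments and the sets $y_i^{-1}(a)$ for $i\in[n]$ and $a\in A$. Then every $y_i$ lies in $A[c]$.

The formula has a quantified variable $x_y$ for each $y\in A[c']$, and its $i$-th free variable is set equal to $x_{y_i}$. For each $c'$-partition $P$, each relation symbol $R$, and each tuple $(z_1,\dots,z_s)$ of points of $A[P]$ that lies in $R^\A$ coordinatewise, it has the conjunct $R(x_{z_1},\dots,x_{z_s})$. There are at most $(1+m+n|A|)^{c'}$ partitions, and each has at most $2^{c'}$ blocks. So the formula can be constructed in polynomial time.

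The assignment $x_y=y(j)$ shows that the formula holds in $\A$ at $g_j$. For a polymorphism $f$, the assignment $x_y=f(y)$ shows that it holds in $\B$ at $f(g_1,\dots,g_m)$.

Conversely, let $\tau$ be a satisfying assignment in $\B$. On a cell $A[P]$, which we identify with $A^P$, it is a homomorphism $\A^P\to\B$. Its minor along a map that chooses one position from each block is an $m$-ary polymorphism agreeing with $\tau$ on $A[P]$. Hence $\tau$ is a local solution of level $c'$. By gluing, some polymorphism $f$ satisfies $f(y_i)=\tau(y_i)$ for all $i$. The free variables thus take the value $f(g_1,\dots,g_m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
There are $2^{\mathrm{poly}(n)}$ formulas of polynomial length, up to renaming quantified variables. So short definitions imply few subpowers.

Suppose that $\A$ has few subpowers. By Theorem~\ref{thm:edge}, Theorem~\ref{thm:promise} applies with $\B=\A$. Let $R\subseteq A^n$ be nonempty and pp-definable. It is preserved by the polymorphisms of $\A$; let $g_1,\dots,g_m$ be a minimal set that generates $R$ under them. By minimality, distinct nonempty subsets of this set generate distinct relations, and all of these are pp-definable by Theorem~\ref{thm:promise}. Hence $2^m-1\le2^{\mathrm{poly}(n)}$, so $m$ is polynomial in $n$. Theorem~\ref{thm:promise} now gives a definition of $R$ of polynomial length. If an empty relation is pp-definable, then some fixed pp-sentence is false in $\A$, and it defines the empty relation of every arity.
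\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:algebra}]
Apply Theorem~\ref{thm:glue} to the minion of term operations with $c=|A|$, and put $h=2^{c'}$. Let $R_0\subseteq A^{A^h}$ be the set of $h$-ary term operations. A nonempty $n$-ary subpower has polynomially many generators, by Theorem~\ref{thm:edge} and the counting argument above. Use the frame and the variables from the proof of Theorem~\ref{thm:promise}. For each $c'$-partition $P$, choose a map $\pi\colon[m]\to[h]$ whose nonempty fibres are the blocks of $P$, and impose $R_0$ on the tuple $(x_{w\circ\pi})_{w\in A^h}$. The satisfying assignments are exactly the local solutions of level $c'$, so the formula defines the subpower.
\end{proof}

\begin{remark}
Bul\'in and Kompatscher~\cite{BK} observed that short definitions provide certificates of non-membership in a subpower given by generators. Since the formula above is explicit, fixing its free variables turns such a membership question into an instance of a CSP with an edge polymorphism, to which the algorithm of~\cite{IMMVW} applies.
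\end{remark}

We turn to the proof of Theorem~\ref{thm:glue}. Let $e$ be the $k$-edge operation. All algebras below have $e$ as their only basic operation and lie in the variety generated by $(B,e)$, which is congruence modular.

For a nonempty $S\subseteq A$, put $B_S=\{f(y)\mid f\in\M(m)\}$, where $y\in A^m$ is any point with image $S$. Every point with image contained in $S$ has the form $y\circ\alpha$. So $B_S$ does not depend on the choice of $y$, and $S'\subseteq S$ implies $B_{S'}\subseteq B_S$. Each $B_S$ is a subalgebra of $(B,e)$, and a local solution sends each point $y$ into $B_{\im y}$.

List the nonempty subsets of $A$ in order of nondecreasing size. A \emph{stage} is a pair $(S,\theta)$, where $\theta$ is a congruence of $B_S$. It assigns to each point $y$ a congruence $\sim_y$ of $B_{\im y}$: equality if $\im y$ comes before $S$, the congruence $\theta$ if $\im y=S$, and the full relation if $\im y$ comes after $S$. We write $f\sim f'$ \emph{at $y$} if $f(y)\sim_yf'(y)$. By the choice of the order,
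\begin{equation}\label{eq:mono}
\im y'\subseteq\im y\quad\text{implies}\quad{\sim_{y'}}\subseteq{\sim_y}.
\end{equation}

\begin{definition}
The minion $\M$ \emph{glues at $(S,\theta)$} if for every $c$ there is $c'\ge c$ such that, in every frame and for every local solution $\tau$ of level $c'$, some $f\in\M(m)$ satisfies $f\sim\tau$ at all points of $A[c]$.
\end{definition}

For the next two propositions, let $\theta'<\theta$ be congruences of $B_S$ with no congruence strictly between them, and assume that $\M$ glues at $(S,\theta)$.

\begin{proposition}\label{prop:ab}
If $\theta/\theta'$ is Abelian, then $\M$ glues at $(S,\theta')$.
\end{proposition}

\begin{proposition}\label{prop:nonab}
If $\theta/\theta'$ is not Abelian, then $\M$ glues at $(S,\theta')$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Gluing is trivial at the first set with its full congruence. For each $S$ in turn, descend along a maximal chain of congruences of $B_S$, using Propositions~\ref{prop:ab} and~\ref{prop:nonab}. The stage given by $S$ and equality assigns the same relations as the stage given by the next set and its full congruence. At the final stage every $\sim_y$ is equality.
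\end{proof}

From now on $\sim$ refers to the stage $(S,\theta)$. Call $(s,s')\in\M(I)^2$ a \emph{close pair} if $s\sim s'$ at every point of $A^I$. By~\eqref{eq:mono}, minors of close pairs are close pairs. Both propositions use the following observation.

\begin{lemma}\label{lem:pair}
Let $\tau$ be a local solution of level at least $c$, and let $P$ be a $c$-partition. If $f\in\M(m)$ satisfies $f\sim\tau$ throughout $A[P]$, then there is a close pair $(s,s')$ with $s=f$ and $s'=\tau$ on $A[P]$.
\end{lemma}
\begin{proof}
Let $f'\in\M(m)$ agree with $\tau$ on $A[P]$. Let $\alpha\colon[m]\to[m]$ send each position to the least element of its block. For every $y$ we have $y\circ\alpha\in A[P]$, and $y\circ\alpha=y$ if $y\in A[P]$. By~\eqref{eq:mono}, the minors $s=f^\alpha$ and $s'=f'^\alpha$ are as required.
\end{proof}

\subsection{\texorpdfstring{Proof of Proposition~\ref{prop:ab}}{The Abelian step}}

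Write $\bar u$ for the image of $u\in B_S$ in $\bar B=B_S/\theta'$, and put $\mu=\theta/\theta'$. Let $p$ be the term from Theorem~\ref{thm:comm}. For $a\in\bar B$, let $G_a$ be the $\mu$-class of $a$, regarded as an Abelian group with zero $a$. Put $M=\prod_{a\in\bar B}G_a$.

For $u\mathrel\theta u'$, define
\[
D(u,u')=\big(p(a,\bar u,\bar u')\big)_{a\in\bar B}.
\]
This belongs to $M$, because $p(a,\bar u,\bar u')\mathrel\mu p(a,\bar u,\bar u)=a$. For every $b\in G_a$ we have
\begin{equation}\label{eq:shift}
p(b,\bar u,\bar u')=b+D(u,u')_a\quad\text{in }G_a .
\end{equation}
To see this, apply the last identity of Theorem~\ref{thm:comm} with $f=p$ to the tuples $(b,\bar u,\bar u)$, $(a,\bar u,\bar u)$ and $(a,\bar u,\bar u')$. Its left-hand side is $p(b,\bar u,\bar u')$, and its right-hand side is $p(b,a,D(u,u')_a)$.

Let $\K(I)$ be the group of functions $S^I\to M$ generated by the functions $y\mapsto D(s(y),s'(y))$, where $(s,s')$ is a close pair. Then $\K$ is a minion closed under addition, so it glues by Theorem~\ref{thm:linear}.

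\begin{proof}[Proof of Proposition~\ref{prop:ab}]
Given $c$, let $c_1$ be the level provided by gluing for $\K$. Let $c'$ be the level provided for $c_1$ by gluing at $(S,\theta)$. Take a local solution $\tau$ of level $c'$, and $f\in\M(m)$ with $f\sim\tau$ on $A[c_1]$.

Define $\kappa(y)=D(f(y),\tau(y))$ for $y\in S[c_1]$. By Lemma~\ref{lem:pair}, $\kappa$ is a local solution of level $c_1$ for $\K$. So it agrees on $S[c]$ with a member of $\K(m)$. As $M$ is finite, that member is a sum of generators. Thus there are close pairs $(s_1,s_1'),\dots,(s_N,s_N')$ with
\[
D(f(y),\tau(y))=\sum_{j=1}^ND(s_j(y),s_j'(y))\qquad\text{for all }y\in S[c].
\]
Put $f_0=f$ and $f_j=p(f_{j-1},s_j,s_j')$. These functions lie in $\M(m)$.

Let $y\in A[c]$. If $\im y$ comes before $S$, then $s_j(y)=s_j'(y)$ for all $j$, and so $f_N(y)=f(y)=\tau(y)$. If $\im y=S$, put $a=\overline{f(y)}$. Applying~\eqref{eq:shift} repeatedly in $G_a$ gives
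\[
\overline{f_N(y)}=\sum_{j=1}^ND(s_j(y),s_j'(y))_a=D(f(y),\tau(y))_a=p\big(a,a,\overline{\tau(y)}\big)=\overline{\tau(y)} .
\]
Nothing is required at the other points. Hence $f_N$ witnesses gluing at $(S,\theta')$.
\end{proof}

\subsection{\texorpdfstring{Proof of Proposition~\ref{prop:nonab}}{The non-Abelian step}}

The next lemma is a variant of the theorem of Kearnes and Szendrei~\cite{KS} that critical relations of large arity have the parallelogram property. We include a direct proof. A binary relation is viewed as a bipartite graph.

\begin{lemma}\label{lem:hull}
Let $R$ be a subalgebra of $C\times\prod_{i\in I}C_i$, where the factors are finite algebras with a $k$-edge operation $e$. Suppose that $a\in C$ and $b\in\prod_iC_i$ are connected by a path in $R$. Suppose also that, for every $J\subseteq I$ with $|J|\le k-2$, the pair $(a,b|_J)$ lies in the corresponding projection of $R$. Then $(a,b)\in R$.
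\end{lemma}
\begin{proof}
Suppose not, and choose a minimal $J$ such that $(a,b|_J)$ is not in the projection of $R$. Then $|J|\ge k-1$. Projection preserves paths, so we may assume that $J=I$. By minimality, $R$ contains pairs $(a,b^2),\dots,(a,b^k)$ in which each $b^j$ differs from $b$ in just one coordinate, and these $k-1$ coordinates are distinct.

Let $R'\supseteq R$ be a subalgebra that is maximal subject to omitting $(a,b)$. The component of $R'$ containing $a$ and $b$ is not a complete bipartite graph. So there are $(u,w),(u,w'),(u',w)\in R'$ with $(u',w')\notin R'$. By maximality,
\[
(a,b)=g\big((u',w'),r_1,\dots,r_\ell\big)
\]
for some term $g$ and some $r_1,\dots,r_\ell\in R'$. Replacing the first argument by $(u,w')$, $(u',w)$ and $(u,w)$ shows that $R'$ contains pairs of the form $(a',b)$, $(a,b')$ and $(a',b')$.

Put $a''=e(a,a',a,\dots,a)$. The edge identities, applied in each coordinate, give
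\begin{align*}
e\big((a,b'),(a',b'),(a,b^2),(a,b^2),\dots,(a,b^2)\big)&=(a'',b^2),\\
e\big((a,b^2),(a',b),(a,b^2),(a,b^3),\dots,(a,b^k)\big)&=(a'',b),\\
e\big((a'',b^2),(a,b^2),(a'',b),(a,b^3),\dots,(a,b^k)\big)&=(a,b).
\end{align*}
Hence $(a,b)\in R'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nonab}]
Given $c$, let $c'\ge2ck$ be at least the level provided for $2c$ by gluing at $(S,\theta)$. Let $\tau$ be a local solution of level $c'$. For a set $Z$ of points of $A[c]$ with image $S$, say that $f\in\M(m)$ is \emph{correct on $Z$} if
\[
f\sim\tau\text{ on }A[2c]\qquad\text{and}\qquad f(z)\mathrel{\theta'}\tau(z)\text{ for all }z\in Z.
\]
Some function is correct on $\emptyset$. We show that if $f$ is correct on $Z$, and $y\in A[c]$ has image $S$, then some function is correct on $Z\cup\{y\}$. The proposition follows by induction. We may assume that $f(y)$ and $\tau(y)$ are not $\theta'$-related.

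We work with congruences of the algebra $\M(m)$. Let $\beta$ relate two functions if they are $\sim$-related throughout $A[2c]$. For $z\in Z\cup\{y\}$, let $\eta_z$ relate two functions if their values at $z$ are $\theta'$-related. Put $\eta=\eta_y$, and let $\eta^+$ relate two functions if their values at $y$ are $\theta$-related. Then $\beta\le\eta^+$. Evaluation at $y$ maps $\M(m)$ onto $B_S$, so $\eta^+$ covers $\eta$, and $[\eta^+,\eta^+]\not\le\eta$ by Theorem~\ref{thm:comm}.

Call a congruence $\alpha$ \emph{large} if $\alpha\vee\eta=\eta^+$. The meet of two large congruences is large. Indeed,
\[
[\eta^+,\eta^+]=[\alpha_1\vee\eta,\alpha_2\vee\eta]\le(\alpha_1\wedge\alpha_2)\vee\eta\le\eta^+,
\]
so $(\alpha_1\wedge\alpha_2)\vee\eta$ cannot be $\eta$ and must be $\eta^+$.

Let $z\in Z$. The points $y$ and $z$ lie in the cell of one $2c$-partition. Lemma~\ref{lem:pair} gives a close pair $(s,s')$ that agrees with $(f,\tau)$ at both points. This pair belongs to $\beta\wedge\eta_z$ but not to $\eta$, so $\beta\wedge\eta_z$ is large. The same argument with $y$ alone shows that $\beta$ is large. Hence
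\[
\alpha=\beta\wedge\bigwedge_{z\in Z}\eta_z
\]
is large.

For $u\in\M(m)$, let $\lambda(u)$ be the tuple that lists the $\sim_w$-class of $u(w)$ for every $w\in A[2c]$, and the $\theta'$-class of $u(z)$ for every $z\in Z$. The map $\lambda$ is a homomorphism with kernel $\alpha$. Define $\lambda(\tau)$ in the same way; then $\lambda(\tau)=\lambda(f)$. Consider the subalgebra
\[
R=\big\{\big(u(y)/\theta',\ \lambda(u)\big)\ \big|\ u\in\M(m)\big\}.
\]
We check the hypotheses of Lemma~\ref{lem:hull} for $a=\tau(y)/\theta'$ and $b=\lambda(\tau)$.

Choose $f'\in\M(m)$ with $f'(y)=\tau(y)$. Then $(f,f')\in\eta^+=\alpha\vee\eta$, so $f$ and $f'$ are joined by a chain of steps in $\alpha$ and $\eta$. Consecutive functions in the chain give edges of $R$ with a common endpoint. The edge of $f$ contains $b$, and the edge of $f'$ contains $a$. So $a$ and $b$ are connected.

Any $k-2$ coordinates of $\lambda$ refer to at most $k-2$ points of $A[2c]$. Together with $y$, these lie in the cell of one $2ck$-partition. On that cell $\tau$ agrees with a member of $\M(m)$, which gives the condition on projections.

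Lemma~\ref{lem:hull} now yields $u\in\M(m)$ with $u(y)\mathrel{\theta'}\tau(y)$ and $\lambda(u)=\lambda(\tau)$. This function is correct on $Z\cup\{y\}$.
\end{proof}

\section{Conclusion}

We have shown that few subpowers and short definitions are the same property, and that one explicit formula works in all cases. The argument does not control the degree of the polynomial, because Theorem~\ref{thm:noeth} gives no bound on the size of generators. In particular, we do not recover in general the bound $O(n^k)$ that is known in the residually finite case~\cite{BK}.

\begin{problem}
Does every finite structure with finitely many relations and a $k$-edge polymorphism have pp-definitions of length $O(n^k)$, or at least of length $O(n^{f(k)})$ for some function $f$?
\end{problem}

For the same reason, the algorithm of Theorem~\ref{thm:promise} is obtained for each fixed template separately.

\begin{problem}
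Can the constant $c'$ in the proof of Theorem~\ref{thm:promise} be computed from $\A$ and $\B$? How fast must it grow with their size?
\end{problem}

\end{document}
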